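# Approximation Schemes for Capacitated k-Median and Facility Location in Doubling Metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a $(1+\varepsilon)$-approximation for uniform capacitated $k$-median in metrics of doubling dimension $d$, running in time $2^{(1/\varepsilon)^{O(d)}}n^{O(1)}$. It violates neither the capacities nor the bound $k$. Previously, no polynomial-time constant-factor approximation was known even in $\mathbb R^3$. With the same ratio and running time we solve facility location with arbitrary hard capacities and opening costs, and $k$-median with arbitrary hard capacities and $(1+\varepsilon)k$ centers. In contrast, uniform capacitated $k$-means is APX-hard in $\mathbb R^3$.

## 1. Introduction

Cohen-Addad, Karthik, Saulpic and Schwiegelshohn [10], improving on [9], almost settled the complexity of approximating $k$-median and $k$-means in $\mathbb R^d$. Their analysis sends a badly cut client to another nearby center. This is impossible when centers have capacities, and the capacitated problems are far less understood.

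An instance consists of clients $P$, facilities $F$, and a metric $\delta$ on the $n$-element disjoint union $X$ of $P$ and $F$. Elements may share a location. Every ball can be covered by $2^d$ balls of half its radius; subsets of $\mathbb R^d$ satisfy this with $O(d)$ in place of $d$. Facility $v$ has an integer capacity $u_v$ and can be opened once. For $S\subseteq F$, let $\operatorname{conn}(S)$ be the least total distance of an assignment of $P$ to $S$ that respects the capacities.

- *Capacitated $k$-median* minimizes $\operatorname{conn}(S)$ subject to $|S|\le k$. It is *uniform* if all $u_v$ equal a number $U$.
- *Capacitated facility location* minimizes $\operatorname{conn}(S)+f(S)$ for given opening costs $f_v\ge0$.

### Previous results

Arora, Raghavan and Rao [2] gave a quasi-polynomial scheme for Euclidean capacitated $k$-median that violates capacities by a factor $1+\varepsilon$. For the uniform problem, Cohen-Addad [8] removed the violation. His running time is $n^{(\log n/\varepsilon)^{O(d)}}$ in doubling metrics and $n^{(1/\varepsilon)^{O(1)}}$ in the plane. Beyond the plane, the best polynomial-time ratio without violation was the general-metric bound $O(\log k)$.

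With $(1+\varepsilon)k$ centers, Cheng, Mo and Ding [7] recently obtained ratios close to $3$ in low dimension: $3-2\varepsilon$ for uniform soft capacities and $1+2e^{-\varepsilon}$ for hard capacities.

Capacitated facility location has constant-factor approximations in general metrics [15, 4]. We know of no earlier polynomial-time approximation scheme for it, even in the plane.

### New results

Fix $d\ge1$. The following algorithms are randomized, succeed with high probability, and run in time $2^{(1/\varepsilon)^{O(d)}}n^{O(1)}$. The exponent of $n$ is an absolute constant. All capacities are respected exactly.

**Theorem 1.** Uniform capacitated $k$-median has a $(1+\varepsilon)$-approximation that opens at most $k$ facilities.

**Theorem 2.** Capacitated facility location with arbitrary capacities and opening costs has a $(1+\varepsilon)$-approximation.

**Theorem 3.** For $k$-median with arbitrary capacities, one can find at most $(1+\varepsilon)k$ facilities whose cost is at most $1+\varepsilon$ times the optimum with $k$ facilities.

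Soft capacities are covered by copying facilities. Under Gap-ETH, even uncapacitated $k$-median in $\mathbb R^d$ has no scheme running in time $2^{o(1/\varepsilon^{d-1})}n^{O(1)}$ [10]. So the dependence on $\varepsilon$ in Theorem 1 is optimal up to the constant in $O(d)$. Arbitrary capacities with exactly $k$ centers remain open.

Theorem 1 does not extend to squared distances.

**Theorem 4.** For some $c>0$, it is NP-hard to approximate uniform capacitated $k$-means in $\mathbb R^3$, with given candidate centers and $U=3$, within a factor $1+c$.

Theorem 1.2 of [8] (arXiv version) states a quasi-polynomial scheme for squared distances too. By Theorem 4, that part of the statement cannot hold unless NP has randomized quasi-polynomial algorithms. We use no result of [8].

### Method

Local search with constant-size swaps gives approximation schemes without capacities [11]. Our moves may change any number of facilities, provided the changes lie near a *thin* set, one with the covering numbers of a curve.

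Section 3 finds such moves by dynamic programming. It adapts portals [1, 17] to the flow, in the spirit of [14], and chooses among several random cuts, as in [5].

Sections 4 and 5 show that every solution far from optimal admits such a move. Section 4 uses the $t\log t$ potential familiar from expander decompositions, and a final step inspired by prize-collecting clustering [6]. Section 5 uses path decompositions as in [15], and Baker's shifting [3].

## 2. Local search with large moves

Constants in $O(\cdot)$ may depend on $d$, except in the exponents written $O(1)$ and $O(d)$. Logarithms are binary. For a vector $x$, write $x(C)=\sum_{v\in C}x_v$. The parameters $D$ and $m$ are defined separately in each section.

### Normalization

Assume $1/n\le\varepsilon\le1$, since for smaller $\varepsilon$ exhaustive search suffices. Guess the largest single distance or opening cost $M$ paid by the optimum, so that $M\le\mathrm{OPT}\le nM$. If $M=0$, serve each location by its largest free facilities.

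Otherwise, delete the facilities with $f_v>M$. Number the components of the graph joining points at distance at most $M$, and put components $a\ne b$ at distance $8nM|a-b|$. Then number the points, and add $\varepsilon M|i-j|/n^2$ to the distance between points $i$ and $j$.

The result is a metric of doubling dimension $O(d)$, and the optimum grows by at most $\varepsilon M$. A solution of new cost at most $4nM$ never assigns across components, so its original cost is no larger. After scaling, we may therefore assume that distances between distinct elements lie in $[2,2^L]$ and that $f_v\le2^L$, where $L=\Theta(\log n)$.

We minimize
$$\Psi(S)=\operatorname{conn}(S)+f(S)+\psi(|S|).$$

- For Theorem 1, $f=0$, and $\psi(s)$ is $0$ for $s\le k$ and $\infty$ otherwise.
- For Theorem 2, $\psi=0$.
- For Theorem 3, $f=0$ and $\psi(s)=\lambda(s-k)^+$. We guess $\lambda$ between $\mathrm{OPT}/(\varepsilon k)$ and twice that value.

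In each case an optimal solution $A^*$ of the original problem has $\Psi(A^*)=\mathrm{OPT}$. It suffices to find $A$ with $\Psi(A)\le(1+\varepsilon)\mathrm{OPT}$ and then rescale $\varepsilon$. For Theorem 3 this inequality implies $|A|\le(1+2\varepsilon)k$.

### Moves

Let $A$ be the current solution, with an optimal assignment $\alpha$ and loads $x^A$. We always close empty facilities. A *load vector for $S$* is a real vector $x$ with total $|P|$ that satisfies $0\le x_v\le u_v$ on $S$ and vanishes elsewhere.

There are two kinds of arcs.

- A *forward arc* joins any two distinct points. Its capacity is unlimited and its cost is its length.
- Each client $p$ has a *backward arc* $(\alpha(p),p)$. Its capacity is $1$ and its cost is minus its length.

A *flow* $g$ gives the arcs nonnegative real values within their capacities. Let $c(g)$ be its cost, $\ell(g)$ its total weighted length, and $\partial g$ its inflow minus outflow. A *forward flow* uses only forward arcs.

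A *move* is a pair $(B,g)$ such that $x^A+\partial g$ is a load vector for $B$ and $\psi(|B|)<\infty$. Define
$$\operatorname{gain}(B,g)=-c(g)+f(A)-f(B)+\psi(|A|)-\psi(|B|).$$
Adding $g$ to the current assignment, with backward arcs cancelling assignment arcs, routes the clients to $B$ at cost $\operatorname{conn}(A)+c(g)$. By the triangle inequality and integrality of min-cost flow, $\Psi(B)\le\Psi(A)-\operatorname{gain}(B,g)$.

Every flow decomposes into weighted simple cycles and simple paths, each path running from a point with $\partial g<0$ to one with $\partial g>0$. For integral flows we use unit weights. We repeatedly use the following consequence.

> (★) If $g_1$ consists of fractions of these paths and cycles, then $x+\partial g_1$ lies coordinatewise between $x$ and $x+\partial g$.

Call $Z\subseteq X$ **$K$-thin** if, for all integers $0\le j\le i$, its intersection with any ball of radius $2^i$ can be covered by $K2^{i-j}$ balls of radius $2^j$. Every set of size at most $K$ is $K$-thin. Put $\gamma=\varepsilon/20$ and
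$$\|g\|_Z=\ell(g)+\sum_v|\partial g(v)|\,\delta(v,Z).$$

A **$K$-witness** is an integral move $(B,g)$ with at most $2n^2$ unit arcs, together with a nonempty $K$-thin set $Z$, such that
$$\operatorname{gain}(B,g)>\gamma\|g\|_Z.$$
Since $A$ has no empty facilities, a move of positive gain has $g\neq0$. Thus a witness has $\|g\|_Z\ge2$.

**Proposition 5.** If a $K$-witness exists, then with probability at least $1/2$ we can find a move of gain at least $\gamma$, in time $n^{O(1)}\exp\big(O(\log(KL)/\varepsilon)^{O(d)}\big)$.

**Proposition 6.** In each of the three settings, if $\Psi(A)>(1+\varepsilon)\mathrm{OPT}$, then a $K$-witness exists with $\log K\le O(\log L/\varepsilon)^{O(1)}$.

*Proof of Theorems 1–3.* Start with all facilities for Theorem 2, and with the $k$ largest otherwise. In each round, run Proposition 5 $O(\log n)$ times and apply a move of gain at least $\gamma$. Stop if none is found.

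There are $n^{O(1)}$ rounds. By Proposition 6, with high probability we stop only when $\Psi(A)\le(1+\varepsilon)\mathrm{OPT}$. The time bound follows because, for fixed $a$, we have $(\log L/\varepsilon)^a\le(\log L)^{2a}+\varepsilon^{-2a}$ and $(\log L)^{2a}=o(\log n)$. ∎

When proving Proposition 6, put $V=\Psi(A)+\mathrm{OPT}$ and take $A^*$ without empty facilities. Let $g^*$ consist of all backward arcs and the arcs of the optimal assignment. Then
$$\operatorname{gain}(A^*,g^*)\ge\varepsilon V/3,\qquad \ell(g^*)+f(A\triangle A^*)\le V.\tag{1}$$

### Tools

**Lemma 7.** (a) In an integral move $(B,g)$, deleting all cycles and all paths with no end in $A\triangle B$ leaves a move to $B$ with no smaller gain.

(b) If a move has $\operatorname{gain}(B,g)>2\gamma\ell(g)$ and $A\triangle B$ is $K$-thin, then a $K$-witness exists.

*Proof.* (a) By (★), what remains is a move to $B$, and each deleted path or cycle is a move to $A$. The latter has nonnegative cost because $\alpha$ is optimal.

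(b) For fixed $B$, maximizing $\operatorname{gain}(B,g)-2\gamma\ell(g)$ is a min-cost flow problem. Take an integral optimum and apply (a). At most $n$ simple paths remain, each with an end in $Z=A\triangle B$. Hence $\|g\|_Z\le2\ell(g)$. ∎

**Lemma 8.** A set of diameter at most $2^i$ has an efficiently sampled random partition into $2^{O(d)}$ parts of diameter at most $2^{i-1}$ that splits any given subset of diameter $s$ with probability $O(s/2^i)$.

*Proof.* Take a $2^{i-3}$-net, which has $2^{O(d)}$ points, and a uniform radius in $[2^{i-3},2^{i-2}]$. Assign each point to the first net point within that radius. For each net point, the radii that split the subset lie in an interval of length $s$. ∎

Applying Lemma 8 recursively and independently, starting from $X$ at level $L$, gives a *hierarchy* of *cells*. Level-$0$ cells are singletons. Put $r(C)=2^i$ for a cell of level $i$.

The *tree distance* $\tau(p,q)$ is the sum of $r(C)$ over the cells containing exactly one of $p,q$. If $C$ is the lowest cell containing distinct points $p,q$, then
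$$\delta(p,q)\le r(C)\le\tau(p,q)\le2r(C).$$
Let $\operatorname{cut}_g(C)$ be the flow on arcs with exactly one end in $C$. The tree length of $g$ is
$$\tau(g)=\sum_Cr(C)\operatorname{cut}_g(C)\ \ge\ \sum_Cr(C)\,|\partial g(C)|.\tag{2}$$
Given $D$, the *ports* of a cell are its descendants $D$ levels below it, or its singletons if its level is less than $D$.

**Lemma 9.** For every flow $g$ there is a hierarchy with $\tau(g)=O(L\,\ell(g))$ in which every ball of radius $2^i$ meets $O(L)$ cells of level $i$.

*Proof.* Lemma 8 and Markov's inequality give the first property with probability at least $2/3$.

Fix a ball of radius $2^i$, and let $b$ bound the number of parts in Lemma 8. Call the nonempty intersections of the ball with cells *fragments*. For a large enough constant $a$, and conditionally on the past, a fragment is ever split at a level above $i+a$ with probability at most $1/(2b)$. If so, it produces at most $b$ fragments.

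The number of fragments down to level $i+a$ is therefore dominated by the size of a subcritical branching process with bounded offspring, which has an exponential tail. The remaining $a$ levels contribute a constant factor. A union bound over the $n(L+1)$ balls gives the second property with probability at least $2/3$. ∎

We also use the Hobby–Rice theorem [13] in the following form: *given two integrable functions on an interval, some subinterval carries half the integral of each.*

## 3. Finding a move: proof of Proposition 5

For a sufficiently large constant $c_0$, set
$$D=\lceil\log(c_0L^2/\gamma^2)\rceil,\qquad J=\min\{D,\lceil\log(c_0D^2\log(KL)/\gamma)\rceil\},\qquad m=c_0\sqrt L+(2^J)^{O(d)}.$$

### 3.1 The dynamic program

Sample *three* independent partitions of $X$ by Lemma 8. For every resulting cell sample three more, and continue to level $0$. This produces at most $3^{L+1}n=n^{O(1)}$ cells.

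Fix a *hub* $z_C$ in each cell $C$. In each cell of level $i-1$, fix a $2^{i-D}$-net, whose $(2^D)^{O(d)}$ points are its *portals*. For a vector $y$ supported in $C$, write $[y]_C=y-y(C)\mathbf 1_{z_C}$.

A *plan* consists of the following.

1. A tree rooted at $X$, in which each node is a leaf or is divided by one of its three partitions. An arc is *owned* by the lowest node containing both its ends.

2. A *pattern* $\nu_C$ for each internal node. This is an integer vector supported on at most $m$ portals of its children. Its entries have absolute value at most $2n^2$ and at most $D+1$ significant binary digits. For leaves, $\nu_C=0$.

   An entry at portal $p$ in a level-$i$ pattern is *collected* by the level-$(i-D)$ node containing $p$, or by the leaf containing $p$ if there is no such node. Let $\omega_C$ be the vector sum of the entries collected by $C$.

3. For each node $C$, a flow $g_C$ with $\partial g_C=[\nu_C-\omega_C]_C$. It uses forward arcs inside $C$ and backward arcs owned by $C$.

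4. A set $B$ with $\psi(|B|)<\infty$ and an integral load vector $x^A+b$.

A plan defines a flow. Take all the $g_C$. In each leaf, send $b_v$ units from the hub to each point $v$. For each non-root node $C$, send
$$q_C=b(C)-\sum_{C'\text{ among the }D\text{ nearest proper ancestors of }C}\nu_{C'}(C)$$
units from its parent's hub to its own. These additions use forward arcs, and negative amounts travel in the opposite direction.

The boundary of this flow is $b$. Indeed, $\sum_C(\nu_C-\omega_C)=0$, and the hub terms cancel. At a leaf, $\omega_C(C)+q_C-b(C)=0$. At an internal node, with $q_X=0$,
$$q_C-\sum_{C'\text{ child of }C}q_{C'}=\nu_C(C)-\omega_C(C).$$
Each backward arc has one owner. So every plan is a move.

We find a plan of maximum gain by dynamic programming. A state consists of a cell $C$, the patterns of its $D$ nearest proper ancestors, and the integers $b(C)$ and $|B\cap C|$. Its value is the least flow and opening cost in the subtree, including the cost of sending $q_C$.

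- If $C$ is made a leaf, we find $g_C$ by min-cost flow. Independently, we find the open facilities and their loads by a knapsack recursion.
- Otherwise we enumerate the partition and pattern, find $g_C$ by min-cost flow, and distribute the two integers among the children, one child at a time.

At the root we require $b(X)=0$ and add $\psi(|B|)$.

A node has $\exp(O(Dm))$ patterns, so the time is $n^{O(1)}\exp(O(D^2m))$. Since $aD^2\sqrt L\le L+a^2D^4$ for every $a$, this is within the claimed bound.

It remains to show that a good plan exists. Fix a witness $(B,g,Z)$ and regard $g$ as a multiset of unit arcs.

### 3.2 Few levels are bad

Let arc $e$ have length $\ell_e$ and tail $p_e$. Let $\mu$ be the measure that places mass $\ell_e$ at $p_e$ for every $e$. Define
$$\phi_e(j)=2^{-j}\mu(\operatorname{Ball}(p_e,2^j)),\qquad s_e=\lceil\log\max\{\ell_e,\delta(p_e,Z)\}\rceil .$$
Level $i$ is *good* for $e$ if $\phi_e(j)\ge\phi_e(i+1)/2$ for some $j\in[s_e,i-D]$. It is *bad* if it is not good and $s_e-D-1\le i\le L$. Let $\beta_e$ be the number of bad levels.

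**Lemma 10.** $\sum_e\ell_e\beta_e=O(D\log(KL))\,\ell(g)$.

*Proof.* Put $M_e(i)=\max_{s_e\le j\le i}\phi_e(j)$. A bad level $i\ge s_e+D$ has $M_e(i+1)>2M_e(i-D)$. Telescoping gives
$$\beta_e\le2D+1+(D+1)\log\frac{M_e(L+1)}{\phi_e(s_e)}.\tag{3}$$
For fixed $s\le i$,
$$\sum_{e:\,s_e=s}\ell_e\frac{\phi_e(i)}{\phi_e(s)}=2^{s-i}\sum_y\mu(y)\sum_{\substack{e:\,s_e=s\\ \delta(p_e,y)\le2^i}}\frac{\ell_e}{\mu(\operatorname{Ball}(p_e,2^s))}.$$
The tails in the inner sum lie within $2^s$ of $Z\cap\operatorname{Ball}(y,2^{i+1})$. By thinness and doubling, they are covered by $O(K2^{i-s})$ sets of diameter at most $2^s$. Each such set contributes at most $1$ to the inner sum. Hence the whole expression is $O(K\ell(g))$.

Summing over $s$ and $i$ gives $\sum_e\ell_eM_e(L+1)/\phi_e(s_e)=O(KL^2\ell(g))$. Now apply Jensen's inequality to (3). ∎

### 3.3 A plan close to the witness

**The tree.** Build it from the top down. A level-$i$ cell is a leaf if $i=0$ or its distance from $Z$ exceeds $2^{i+D}$. Thus an arc $e$ inside an internal level-$i$ node has $i\ge s_e-D-1$.

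Consider such a node $C$. Each arc $e$ inside $C$ for which $i$ is good has a ball $\operatorname{Ball}(p_e,2^{j_e})$ certifying this, and the ball contains both ends of $e$. Select disjoint balls greedily by decreasing radius. Every certifying ball then lies in a selected ball with its radius tripled.

The union $\Omega$ of the selected balls lies in $\operatorname{Ball}(p_e,2^{i+1})$ for each such $e$. So each selected ball has measure at least $2^{j_e-i-2}\mu(\Omega)$. By disjointness, the selected radii sum to at most $2^{i+2}$. By Lemma 8, a random partition of $C$ splits $O(1)$ tripled balls in expectation.

Use one of the first two partitions if it splits at most $\sqrt L$ tripled balls. Otherwise say that $C$ *fails*, and use the third. Failure has probability $O(1/L)$ and is independent of the third partition.

**The patterns.** Assign each end $p$ of an arc owned by $C$ to a portal $\hat p$ of the child containing $p$.

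- Suppose $C$ does not fail and its level is good for the arc. Then the arc lies in a split tripled ball. Using one portal per split ball and child, we get $\delta(p,\hat p)=O(2^{i-D})$.
- Otherwise use a $2^{i-J}$-net of the child's portals. Then $\delta(p,\hat p)=O(2^{i-J})$.

At most $m$ portals are used. At each, take the number of assigned heads minus the number of assigned tails, and round towards zero to $D+1$ significant digits. This defines $\nu_C$. The total rounding error is at most $2^{-D}$ per arc end.

**The loss.** Use the set $B$ and $b=\partial g$. Let $g^C$ be the part of $g$ owned by $C$. Obtain $g_C$ by adding a forward flow to $g^C$. At an internal node this forward flow must have boundary
$$[\nu_C-\partial g^C-\omega_C]_C,$$
and at a leaf it must have boundary
$$\Big[\sum_{C'}\partial g^{C'}\big|_C-\omega_C-b|_C\Big]_C,$$
where $C'$ ranges over all proper ancestors. At every node we also have $b(C)=\sum_{C'}\partial g^{C'}(C)$, which we substitute into $q_C$. All these expressions are linear, so we can bound their terms separately.

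Routing $b$ to and from the leaf hubs costs at most $2\cdot2^{-D}\|g\|_Z$, by the rule for leaves. One unit of rounding error at level $i$ costs $O(2^i)$ in total.

Now consider an end $p$ of an arc owned by an internal node of level $i$. Let $\rho_p=2^j$ if the children of a level-$j$ node separate $p$ from $\hat p$. Let $\rho_p=0$ if they lie in the same leaf. At the owner, this end costs $\delta(p,\hat p)$. Below the owner there are two cases.

- If $p$ and $\hat p$ lie in one leaf and that leaf collects the entry, the only further cost is another $\delta(p,\hat p)$.
- Otherwise, join $p$ to its leaf's hub and $\hat p$ to its collector's hub. Both nodes have diameter at most $\max\{2^{i-D},\rho_p\}$. The end contributes to $q_C$ only for nodes that contain $p$ or $\hat p$ and have $r(C)$ below this maximum. These costs form a geometric series.

Thus the plan's gain is at least the witness's gain minus
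$$O\Big(2^{-D}\|g\|_Z+\sum_p\Delta_p\Big),\qquad \Delta_p=\delta(p,\hat p)+2^{i-D}+\rho_p.\tag{4}$$

Choosing among three partitions multiplies separation probabilities by at most three. So, conditionally on the choices down to the owner, $\mathbb E\rho_p=O(2^{i-D}+D\,\delta(p,\hat p))$.

Arc $e$ is owned by an internal level-$i$ node with probability $O(\ell_e/2^i)$, and by a failing one with probability $O(\ell_e/(L2^i))$. Therefore
$$\mathbb E\sum_p\Delta_p\le O(D)\sum_e\ell_e\big(L2^{-D}+(\beta_e+1)2^{-J}\big),$$
and the second term can be omitted if $J=D$.

By Lemma 10 and the choice of parameters, the expectation of (4) is at most $\gamma\|g\|_Z/4$. By Markov's inequality, with probability at least $1/2$ the plan has gain at least $\gamma\|g\|_Z/2\ge\gamma$. ∎

## 4. Uniform capacities and at most k centers

We prove Proposition 6 in the setting of Theorem 1. Fix a hierarchy from Lemma 9 for $g^*$. For a large constant $c_0$, put
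$$\eta=\varepsilon/(c_0L^2),\qquad D=\lceil\log(200L/\eta)\rceil.$$
The *spare capacity* of a set $S$ with loads $x$ in a cell $C$ is $U|S\cap C|-x(C)$.

We treat a cycle as a path whose two ends are one of its points. For a fixed path decomposition, define:

- $t(C)$, the total weighted tree length of the paths with both ends in $C$;
- $w(C)$, the total weight of the paths with exactly one end in $C$.

For disjoint cells $Q$ below or equal to $C$,
$$\sum_Qr(Q)w(Q)\le t(C)+r(C)w(C).\tag{5}$$

### 4.1 Halving a flow

**Lemma 11.** There is an integer $m=O(L/\varepsilon)^{O(d)}$ with the following property. Let $x,y$ be load vectors for $A',B'$, and let $g'$ be a decomposed flow with $\partial g'=y-x$. For $I\subseteq X$, put
$$\sigma(I)=|B'\cap I|-|A'\cap I|-\partial g'(I)/U.$$
For every cell $C$ with $t(C)>0$, we can write $g'=g_1+g_2$ with $\tau(g_1)=t(C)/2$. Moreover, there are forward flows $h_i$ and sets $S_i$ such that $x+\partial(g_i+h_i)$ is a load vector for $S_i$ and:

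(a) $\tau(h_i)\le4\cdot2^{-D}\big(t(C)+r(C)w(C)\big)$;

(b) $|S_1|\le|A'|+\sigma(C)/2+m$ and $|S_2|\le|B'|-\sigma(C)/2+m$;

(c) outside $C$, the first set and its loads agree with $(A',x)$, and the second with $(B',y)$.

*Proof.* The quantity $U\sigma$ is the change in spare capacity, so $|\sigma(v)|\le1$ for each point $v$.

List the points of $C$ in depth-first order as consecutive unit intervals. On the interval of $v$, spread two quantities uniformly: $\sigma(v)$, and the weighted tree length of the paths from $v$ that end in $C$. By Hobby–Rice, some subinterval carries half of each total. If it covers a fraction $\theta_v$ of the interval of $v$, put that fraction of each of these paths into $g_1$.

Let $I=\{v:\theta_v>0\}$. Then $\theta_v=1$ on $I$, except possibly at its first and last points. Hence $|\sigma(I)-\sigma(C)/2|\le2$.

Partition $C$ into those two singletons and the maximal cells avoiding them. This gives $O(L)$ cells $Q$, each contained in $I$ or disjoint from it. Choose $m$ so that they have at most $m-2$ ports in total.

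To construct $S_1$, let $(R,\rho)$ agree with $(B',y)$ on $I$ and with $(A',x)$ elsewhere. Put $z=x+\partial g_1$. Outside $C$ we have $z=\rho$. If $Q$ has positive level, then the paths with both ends in $Q$ all lie in $g_1$ when $Q\subseteq I$, and all lie in $g_2$ otherwise. Consequently
$$\sum_{v\in Q}|z_v-\rho_v|\le w(Q).\tag{6}$$

For each port $\Pi$, let $e=z(\Pi)-\rho(\Pi)$. Add facilities to $R\cap\Pi$, or remove some, until its size is
$$\min\{|R\cap\Pi|+\lceil e/U\rceil,\ |F\cap\Pi|\}.$$
By (★), this size is nonnegative and provides capacity at least $z(\Pi)$. Call the resulting set $S_1$.

At most $|e|/U$ facilities were removed from $\Pi$. So the loads become feasible after moving at most $2\sum_{v\in\Pi}|z_v-\rho_v|$ units within $\Pi$, each over tree distance at most $2r(\Pi)$. Singleton ports need no movement. Now (5) and (6) give (a). Finally,
$$|S_1|\le|R|+\frac{z(X)-\rho(X)}U+m-2=|A'|+\sigma(I)+m-2.$$

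Construct $S_2$ in the same way from $z=x+\partial g_2$, with $(R,\rho)$ equal to $(A',x)$ on $I$ and to $(B',y)$ elsewhere. ∎

### 4.2 A minimal move

Define the *profit* of a flow as $\pi(g)=-c(g)-2\gamma\ell(g)$. It is linear, and $\pi(h)\ge-2\tau(h)$ for every flow $h$. By Lemma 7(b), it suffices to find a move of positive profit whose changed set $A\triangle B$ is thin.

Let $\Phi(t)=\eta t\log(8t)$. On $[1/4,\tau(g^*)]$ we have $\Phi(t)\ge\eta t$ and $\Phi'(t)\le1$. Call a move *promising* if
$$\tau(g)\ge1/4\quad\text{and}\quad\pi(g)\ge\Phi(\tau(g)).$$
By (1) and the choice of $\eta$, the move $(A^*,g^*)$ is promising. By compactness, there is a promising move $(B,g)$ minimizing $T=\tau(g)$. Fix a path decomposition of $g$, and put
$$b=\partial g,\qquad x^B=x^A+b,\qquad\kappa(C)=|B\cap C|-|A\cap C|.$$

If $T<1$, then $B\supseteq A$ by (2), because every facility of $A$ has load at least $1$. Some path or cycle of $g$ has positive profit. On its own it is a move opening at most one facility of $B$, and we are done. So assume $T\ge1$.

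**Step 1: the move cannot be split cheaply.** *Suppose $g=g_1+g_2$ and $t=\min_i\tau(g_i)\ge1/4$. If $h_1,h_2$ are forward flows and both $(S_i,g_i+h_i)$ are moves, then $\xi:=\tau(h_1)+\tau(h_2)>\eta t/3$.*

Otherwise both new moves have tree length in $[1/4,T)$, so neither is promising. Hence
$$\Phi(T)-2\xi\le\sum_i\pi(g_i+h_i)<\sum_i\Phi(\tau(g_i))+\xi\le\Phi(T)-\eta t+\xi,$$
a contradiction.

**Step 2: facilities cannot be saved cheaply.** *No forward flow $h$ with $\tau(h)\le\eta T/100$ turns $x^A$ or $x^B$ into a load vector for a set of size at most $k-2m$.*

Suppose it does. In the case of $x^B$, take $g'=g+h$, which leads from $A$ to the smaller set. In the case of $x^A$, let $g'$ be $g$ plus the reverse of $h$, which leads from the smaller set to $B$.

Apply Lemma 11 to $g'$ at the root. Since $\sigma(X)=|B'|-|A'|$, we get
$$|S_i|\le(|A'|+|B'|)/2+m\le k.$$
In the case of $x^A$, add $h$ to both halves, so that they start from $x^A$.

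We now have two moves that share $g$ between them. Each contains a part of $g$ of tree length at least $(T-\tau(h))/2\ge T/3$. Their additional forward flows have total tree length at most
$$3\tau(h)+16\cdot2^{-D}T\le\eta T/9.$$
This contradicts Step 1.

**Step 3: no cell contains too much flow.** *Let $K_1=400m/\eta$. Then $t(C)\le K_1Ur(C)$ for every cell $C$.*

Grouping paths by the lowest cell that contains both ends gives
$$w(C)\le\sum_{C'\text{ proper ancestor of }C}t(C')/r(C').\tag{7}$$
Choose $C$ maximizing $t(C)/r(C)$, and suppose this ratio exceeds $K_1U$. By (7), $r(C)w(C)\le L\,t(C)$.

Moving the load of $2m$ facilities within $C$ takes tree length at most $4mUr(C)\le\eta t(C)/100$. By Step 2, both $A$ and $B$ therefore have spare capacity less than $2mU$ in $C$. Thus $|\sigma(C)|\le2m$.

Apply Lemma 11 to $g$ at $C$. It gives $|S_1|\le|A|+2m$ and $|S_2|\le|B|+2m$. Close facilities inside $C$ until $|S_1|\le|A|$ and $|S_2|\le|B|$. By part (c), the displaced load still fits inside $C$. The additional forward flows have total tree length at most
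$$8\cdot2^{-D}(L+1)\,t(C)+\eta t(C)/50\le\eta t(C)/6.$$
This contradicts Step 1 with $t=t(C)/2$.

Combining Step 3 with (5) and (7), the level-$j$ cells $Q$ below or equal to any cell $C$ satisfy
$$\sum_Q|b(Q)|\le(L+1)K_1U\,r(C)/2^j.\tag{8}$$

**Step 4: few cells change their number of facilities.** *Let $K_2=(L+2)K_1$. For the same cells, $\sum_Q|\kappa(Q)|\le2K_2\,r(C)/2^j$.*

Put $q=r(C)/2^j$ and suppose $\sum_Q\kappa(Q)^+>K_2q$. We save $2m$ facilities of $B$ cheaply, contradicting Step 2. The negative parts are bounded in the same way, using $A$.

The spare capacity $s(E)$ of $B$ in any cell $E$ satisfies
$$s(E)\ge\big(U\kappa(E)-|b(E)|\big)^+.\tag{9}$$
By (8), it follows that $s(C)\ge K_1U\ge2mU$.

Choose $Y\subseteq(B\setminus A)\cap C$ with $|Y\cap Q|=\kappa(Q)^+$ for each $Q$, and $|Y\cap E|\le\kappa(E)^+$ for all their descendants $E$. This can be done from the top down, because $\kappa^+$ is subadditive. Note that $|Y|>K_2q$. Close a uniformly random $2m$-subset $Y'$ of $Y$.

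Reassign the displaced load from the bottom up, absorbing as much as possible within each cell. The amount that leaves $E$ is
$$o(E)=\big(U|Y'\cap E|-s(E)\big)^+,$$
and the reassignment has tree length $2\sum_Er(E)o(E)$. Only cells strictly below $C$ contribute.

Suppose $E$ has level at most $j$ and $a=|Y'\cap E|>0$. Then $a\le\kappa(E)$, and we claim
$$o(E)\le a\,|b(E)|/\kappa(E).$$
If $|b(E)|\ge U\kappa(E)$, this follows from $o(E)\le Ua$. Otherwise (9) gives $o(E)\le\big(|b(E)|-U(\kappa(E)-a)\big)^+$, and we use $U>|b(E)|/\kappa(E)$. Taking expectations,
$$\mathbb E\,o(E)\le2m\,|b(E)|/|Y|.$$

For $E$ above level $j$, the quantity $o(E)$ is at most the sum of $o(Q)$ over its level-$j$ descendants. The values $r(E)$ on the levels between $Q$ and $C$ sum to at most $q\,r(Q)$. By (2), the expected tree length of the reassignment is therefore at most
$$2(1+q)\frac{2m}{|Y|}\,T\le\frac{8mT}{K_2}\le\frac{\eta T}{100}.$$
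This is the required contradiction.

**Step 5: separating isolated changes.** For a move, with its own function $\kappa$, define
$$W(C)=\sum_{E\text{ below or equal to }C}r(E)\,|\kappa(E)|.$$
By Step 4, our move has $W(C)\le2(L+1)K_2\,r(C)$. Call $C$ *faint* if $0<W(C)\le\eta r(C)/10$. A faint cell has $\kappa(C)=0$.

Take a lowest faint cell $C$. Let $B_1$ agree with $B$ inside $C$ and with $A$ outside. Let $B_2$ agree with $A$ inside $C$ and with $B$ outside. Then $|B_1|=|A|$ and $|B_2|=|B|$. We split $g$ into moves to these two sets.

Match $(A\setminus B)\cap C$ with $(B\setminus A)\cap C$ greedily from the bottom up. Exactly $|\kappa(E)|$ pairs leave each cell $E$ below $C$, so the pairs have total tree length $W(C)$. Contract each pair, and decompose $g$ into simple paths and cycles in the contracted graph. Let $g_1$ consist of those lying entirely in $C$, and let $g_2$ be the rest. By (★), $g_i$ gives feasible loads for $B_i$ in the contracted instance.

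Now expand a pair $(a,a')$, where $a\in A$ and $a'\in B$. The members of $g_2$ visiting this pair also leave $C$, so their total weight is at most $\operatorname{cut}_g(C)$. Each visits the pair once. Thus $|\partial g_2(a)|$ and $|\partial g_2(a')|$ are at most $\operatorname{cut}_g(C)$.

The flow $g_1$ leaves load $-\partial g_2(a)$ at the closed facility $a$, and $g_2$ leaves load $\partial g_2(a')$ at the closed facility $a'$. Cancel these loads by forward arcs within the pairs. This gives two moves, with additional tree length at most
$$2\operatorname{cut}_g(C)\,W(C)\le\eta\,r(C)\operatorname{cut}_g(C)/5.$$

Set the first move aside and repeat on the second, until no faint cell remains. Every cell chosen later is an ancestor of $C$ or is disjoint from it, so the added arcs do not increase its cut. By (2), the total loss of profit is at most $2\eta T/5<\pi(g)$. Hence one of the resulting moves has positive profit.

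Let $Z$ be its changed set. Splitting never increases any $|\kappa(E)|$, so this move still has $W(C)\le2(L+1)K_2\,r(C)$ for all $C$. Because we always chose a lowest faint cell, every cell $E$ containing some but not all of $Z$ has $W(E)>\eta r(E)/10$.

It follows that at most $O(LK_2/\eta)\,2^{i-j}$ level-$j$ descendants of a level-$i$ cell meet $Z$. By Lemma 9, $Z$ is $K$-thin with $K=O(L^2K_2/\eta)=O(L/\varepsilon)^{O(d)}$. ∎

## 5. Arbitrary capacities

We prove Proposition 6 in the other two settings. Put $Y=A\triangle A^*$ and apply Lemma 7(a) to $g^*$. We obtain a flow $g$ satisfying (1) that consists of at most $n$ unit paths, each with an end in $Y$. Each $v\in Y$ is an end of $n_v$ paths, where $1\le n_v\le u_v$.

Fix a hierarchy from Lemma 9 for $g$. Choose $D\ge1$ with $2^D=O(L/\varepsilon)$ and $2^{-D}\tau(g)\le\varepsilon V/200$.

**Rounding part of the flow.** Let $g_\beta$ consist of fractions of the paths of $g$, and let $\theta_v$ be its share of the paths at $v\in Y$. The resulting load at $v$ is $y_vn_v$, where $y_v=\theta_v$ for $v\in A^*$ and $y_v=1-\theta_v$ for $v\in A$.

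Suppose the fractional coordinates of $y$ are covered by disjoint groups. In each group, fix $s$ linear functions of $y$, including $\sum n_vy_v$. The points of the unit cube on which these functions keep their values form a polytope. Replace $y$ by a random vertex $\tilde y$ of this polytope, with mean $y$. A vertex has at most $s$ fractional coordinates.

Open $A\cap A^*$ and all $v$ with $\tilde y_v>0$. Change the loads to $\tilde y_vn_v$ by a forward flow $h_\beta$ within the groups. By (★), this gives a move $(B_\beta,g_\beta+h_\beta)$. The expected load moved within a group is
$$\sum_vn_v\,\mathbb E(y_v-\tilde y_v)^+\le\sum_vn_v\min\{\theta_v,1-\theta_v\}.\tag{10}$$

### 5.1 Facility location

**Blocks.** The *leader* of a cell meeting $Y$ is its most expensive member of $Y$, with ties broken consistently. Let $C_v$ be the highest cell led by $v$. Define a tree on $Y$ in which the parent of $v$ is the leader of the parent cell of $C_v$.

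Each vertex of this tree has $O(L)$ children, and the subtree of $v$ is $Y\cap C_v$. The leader of a port of $C_v$ is at most $D$ generations below $v$.

Put $H=\lceil30(D+1)/\varepsilon\rceil$ and choose a uniformly random residue modulo $H$. Call a non-root vertex a *head* if its depth has this residue. Deleting the edges from heads to their parents divides $Y$ into *blocks*.

In this subsection, a port means a port of $C_v$ that meets $Y$, for some head $v$. Its leader lies in the block of $v$, so distinct ports have distinct leaders. Each vertex is such a leader with probability at most $(D+1)/H\le\varepsilon/30$.

Assign each path to the block containing the lowest common ancestor of its ends in $Y$. Let $g_\beta$ consist of the paths assigned to block $\beta$. An end in $Y$ is *foreign* if it lies outside the block of its path.

Let $v$ be a head whose subtree contains a foreign end and lies below the path's block. Then $C_v$ contains exactly one end of the path. So the ports of $C_v$ have diameter at most $2^{-D}$ times the path's tree length.

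**The moves.** Round $g_\beta$ with $s=1$, using these groups:

- for each port of the head of $\beta$, the members of $\beta$ in that port;
- for each port of the head of a child block, all members of $Y$ in that port.

These groups are disjoint and cover all fractional coordinates. The new loads are integral, because each group has integral total load and at most one fractional coordinate.

In (10), bound the term of $v$ by $n_v(1-\theta_v)$ for the first kind of group, and by $n_v\theta_v$ for the second. Both count foreign ends, and each foreign end is counted twice overall. Even if every moved unit is charged the full diameter of its port, we get
$$\mathbb E\sum_\beta\ell(h_\beta)\le4\cdot2^{-D}\tau(g)\le\varepsilon V/50.$$

Each port is used by two blocks. Each use rounds up at most one facility, which costs no more than the port's leader. So the expected extra opening cost is at most $\varepsilon V/15$. The shares of each $v$ sum to $1$ over the blocks, and hence
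$$\mathbb E\sum_\beta\operatorname{gain}(B_\beta,g_\beta+h_\beta)\ge\Big(\frac13-\frac1{50}-\frac1{15}\Big)\varepsilon V>3\gamma V.$$

Let $Z_\beta$ consist of $\beta$ and the port leaders of its child blocks. Then $|Z_\beta|\le K:=O(L)^{H+D+1}$.

A path end outside $Y$ is within the path's length of $Z_\beta$. A foreign end, or an end of an arc of $h_\beta$, is within the diameter of its port. All other ends lie in $Z_\beta$. Therefore
$$\mathbb E\sum_\beta\|g_\beta+h_\beta\|_{Z_\beta}\le2\ell(g)+14\cdot2^{-D}\tau(g)\le3V.$$
Comparing the last two displays, some outcome contains a $K$-witness. ∎

### 5.2 k-median with (1+ε)k centers

Let $N=|Y|$. Since $N\le2k+(|A|-k)^+$, we have $\lambda N\le4V/\varepsilon$. Let $m=O(L/\varepsilon)^{O(d)}$ be the bound on the number of ports arising below, and put $K_0=200m/\varepsilon^2$.

If $N\le K_0$, apply Lemma 7(b) to $(A^*,g)$. Otherwise let $q$ be a power of two with $K_0\le N/q<2K_0$.

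Choose one end in $Y$ of each path as its *key*. List the paths as unit intervals, in depth-first order of their keys. Give each path two masses: $1/n_v$ if its sink $v$ lies in $Y$, and $1/n_v$ if its source $v$ lies in $Y$. Each mass is zero otherwise.

Recursive use of Hobby–Rice divides the list into $q$ parts $g_\beta$. Each has a $1/q$ share of both masses and consists of $O(L)$ intervals.

For a part $\beta$, mark the keys of the first and last path of each of its intervals. Partition $X$ into the marked singletons and the maximal unmarked cells. These $O(L^2)$ cells have at most $m$ ports. Round $g_\beta$ in each port with $s=3$, also preserving the sums of $y$ over $A^*\setminus A$ and over $A\setminus A^*$. Then
$$|B_\beta|\le|A|+\frac{|A^*|-|A|}q+3m,\qquad|A\triangle B_\beta|\le2K_0+3m.$$

The paths keyed in an unmarked cell $Q$ lie all inside or all outside $g_\beta$. Say that $\beta$ *claims* $Q$ if there is such a path and they all lie inside.

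In (10), for $v\in Q$, count the paths at $v$ outside $g_\beta$ if $\beta$ claims $Q$, and those inside $g_\beta$ otherwise. Every counted path is keyed outside $Q$, so its tree length is at least $r(Q)$.

At most one part claims a cell containing $v$, because such cells are nested. So each path is counted with total weight at most $2$, and
$$\mathbb E\sum_\beta\ell(h_\beta)\le2\cdot2^{-D}\tau(g)\le\varepsilon V/100.$$

Fix an outcome satisfying this bound. The function $\psi$ is convex, nondecreasing and $\lambda$-Lipschitz, so the total gain of the $q$ moves is at least
$$\frac{\varepsilon V}3-\frac{\varepsilon V}{100}-3m\lambda q\ \ge\ \Big(\frac13-\frac1{100}-\frac6{100}\Big)\varepsilon V>4\gamma V.$$
Their total length is at most $2V$. Hence one of them satisfies Lemma 7(b), with $K=2K_0+3m$. This completes the proof of Proposition 6. ∎

## 6. Squared distances: proof of Theorem 4

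Consider three-dimensional matching with $3q$ elements, each in at most three triples. Petrank [16] showed that, for some $c_1\in(0,1)$, it is NP-hard to distinguish instances with a perfect matching from those in which every matching has at most $(1-c_1)q$ triples.

**Construction.** The element–triple incidence graph $G$ has maximum degree three. It can therefore be drawn in $\mathbb Z^3$, in polynomial time and size, with edges as internally disjoint lattice paths [12].

Scale the drawing by a large even polynomial factor $a$. Each edge then has a private region of area $\Omega(a^2)$ in which a zigzag can be inserted. Use these zigzags to give all edges the same length $\ell_0$.

Scale again by $s=4q\ell_0$. This gives a lattice graph $\Gamma$ in which each edge of $G$ is a path of length $\ell=s\ell_0$. Note that $s^2=4q\ell$.

Two vertices of $\Gamma$ at Euclidean distance less than $s$ lie on the same scaled unit segment or on two that touch. Touching segments are collinear or perpendicular. So the squared distance between these vertices is at least their distance in $\Gamma$.

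Put a candidate center at every vertex of $\Gamma$. Put four clients at each element vertex, none at each triple vertex, and three at every other vertex. Set $U=3$ and $k=|P|/3$.

**Completeness.** Given a perfect matching, open all non-triple vertices and the $q$ matched triples. Along each edge from an element to its matched triple, every vertex passes one client to the next. The cost is $3q\ell$.

**Soundness.** Consider a solution of cost less than $4q\ell$. Join each client to its center by a shortest path in $\Gamma$. The number of unit edges in the union of these paths is at most the cost of the solution.

Every center serves exactly three clients. So each component of this union contains a multiple of three clients, and hence a multiple of three elements.

A component with $3t>0$ elements contains a subdivided subtree of $G$ spanning them. This tree has at least $\lceil(3t-1)/2\rceil$ triple vertices. It therefore has at least $4t$ edges, unless $t=1$ and it is the star of a single triple.

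These stars form a matching. If every matching has at most $(1-c_1)q$ triples, the cost is at least $(4q-(1-c_1)q)\ell=(3+c_1)q\ell$. This proves the theorem for any $c<c_1/3$. ∎
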